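\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amscd,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem*{assumption}{Assumption}

\def\A{\mathscr A}
\def\T{\mathscr T}
\def\F{\mathscr F}
\def\cx{\mathfrak X}
\def\CC{\mathbb C}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\Sph{\mathbb S}
\def\Gm{\mathbb G_m}
\def\Zl{\ZZ_\ell}
\def\Ql{\QQ_\ell}
\def\Sat{\mathrm{Sat}}
\def\Perf{\mathrm{Perf}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathscr{E}nd}
\def\Aut{\mathrm{Aut}}
\def\HH{\mathrm{HH}}
\def\tr{\mathrm{tr}}
\def\Ktop{K^{\rm top}}
\def\dbg{D^{\beta}(\CC[G])}

\begin{document}

\title[2--Gerbe twisting of derived categories]{2--Gerbe Twisting of Derived Categories and the Twisted Drinfel'd Double}
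\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A 2--gerbe twists a family of derived categories in the way that a gerbe twists a vector bundle. Over $[pt/G]$ the twisted families are the actions of $G$ with an anomaly $\beta\in H^3(G,\CC^*)$, the cocycle of the twisted Drinfel'd double $\dbg$. We determine which twists occur for derived categories of smooth projective varieties and for their admissible subcategories with non--zero Hochschild homology.

First, we prove that a 2--gerbe on a smooth complex variety or global quotient orbifold twists such a family if and only if it is trivial on a finite \'etale cover. Secondly, we deduce that there are no higher Brauer--Severi schemes: a class in $H^3(S,\Gm)$ which is killed by a smooth projective surjection is already killed by a finite \'etale one. Finally, we show that the order of the anomaly of any finite group of autoequivalences of $D^b(X)$ divides the Euler characteristic of $X$. This bound is sharp, and every cocycle is an anomaly.
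\end{abstract}
\maketitle

\section*{Introduction}

Kaufmann and Pham \cite{KP} found the twisted Drinfel'd double $\dbg$ of Dijkgraaf, Pasquier and Roche \cite{DPR} inside the stringy $K$--theory of orbifolds. Their twists are 2--gerbes of a special kind. They live on a global quotient $[X/G]$ and come from $[pt/G]$, so that they disappear on the finite \'etale cover $X$. The case of a general 2--gerbe is left open in \cite{KP}; a related twisted product is constructed in \cite{ARZ}. Behind this lies a basic question: which 2--gerbes are carried by geometric objects at all?

One degree lower the answer is a theorem of Gabber \cite{dJ}. Every $\Gm$--gerbe on a smooth quasi--projective variety carries a non--zero twisted vector bundle, and is killed by a smooth projective morphism, a Brauer--Severi scheme. The fundamental group plays no role. A projective K3 surface, for instance, is simply connected and has an infinite Brauer group.

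For a 2--gerbe $\beta\in H^3(S,\Gm)$ the place of vector bundles is taken by smooth and proper families of categories. Such twisted families appear whenever categories are glued along equivalences which are only given up to isomorphism, as happens in every moduli problem for derived categories. Over $[pt/G]$ they are modules over the tensor category of $G$--graded vector spaces with associator $\beta$, whose center is the category of $\dbg$--modules.

Our main result is that the analog of Gabber's theorem fails as completely as it can. A 2--gerbe twists a family of geometric categories with non--zero Hochschild homology \emph{if and only if it is trivial on a finite \'etale cover}. This is Theorem \ref{mainthm}. Thus every such 2--gerbe is trivial on $X$ for a suitable presentation $S=[X/G]$, as those of \cite{KP} are, and over a simply connected base there are no twists at all. In terms of moduli, a universal family of categories always exists after a finite \'etale base change, see Corollary \ref{modulicor}.

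The theorem has a consequence in which no categories appear. A class in $H^3(S,\Gm)\cong H^3(S,\QQ/\ZZ)$ which dies on the total space of a smooth projective family dies on a finite \'etale cover of $S$. It follows that over a simply connected base every integral homology class of degree three lifts to the total space, see Corollary \ref{topcor}. The rational statement is due to Deligne \cite{D1}, and the difficulty lies in the torsion of the homology of the fibers. The closest integral results known to us come from symplectic topology \cite{AMS,BPX}, following \cite{LM}. They treat all degrees, but special bases such as $S^2$ or stably rational projective varieties.

Our second result concerns the case of a point. A finite group $G$ of autoequivalences of $D^b(X)$ need not act on $D^b(X)$. The obstruction is a class $\beta\in H^3(G,\CC^*)$, the anomaly, which was studied by Beckmann--Oberdieck \cite{BO} and Bayer--Perry \cite{BP}. Theorem \ref{ptthm} says that
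$$\chi(X)\cdot\beta=0 .$$
For groups made from automorphisms and line bundles this can be seen with the Becker--Gottlieb transfer \cite{BG}. We prove it for arbitrary Fourier--Mukai transforms and for admissible subcategories, where $G$ does not act on $X$. In particular the anomaly of every finite group of autoequivalences of a K3 surface is killed by $24$. Conversely every $\beta$ is an anomaly on an Abelian variety, and the bound is attained for every order, see Proposition \ref{realprop}.

The proofs have two ingredients. The first is that the $K$--theory of a twisted family is a twisted module over the $K$--theory of the base. Its lowest two homotopy groups form an ordinary complex $N$, and we show that the Bockstein of $\beta$ acts on $N$ by zero, up to a universal term of order two. The relation of 2--vector bundles to modules over $K$--theory goes back to \cite{BDR}, and a related factor of two was found by Ausoni, Dundas and Rognes \cite{ADR}. This ingredient only sees the topological class of $\beta$, which is often zero. The second ingredient is arithmetic. We apply the first one over a finitely generated field and use Frobenius weights to remove the Bockstein.

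We do not treat phantoms, that is non--zero categories whose Hochschild homology vanishes, nor smooth and proper categories which are not geometric. The orbifolds we consider are global quotients.

The plan is as follows. Section 1 contains the definitions and the two basic sources of twisted families. In Section 2 we derive the equation satisfied by a twisted module over $K$--theory. In Section 3 we apply it to families of categories and sharpen it by means of weights. The theorems are proved in Section 4.

\section{Twisted families of categories}

\subsection{Basic definitions}
Varieties are quasi--projective. An \emph{orbifold} is a connected stack $[X/G]$ with $X$ a smooth complex variety and $G$ a finite group, possibly trivial. Cohomology is \'etale cohomology. By a category we mean a small, idempotent complete, stable $\infty$--category, linear over a base of characteristic zero; equivalently, a dg category up to Morita equivalence.

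\begin{lem}\label{torsionlem}
If $S$ is an orbifold, or a smooth variety over a field of characteristic zero, then $H^3(S,\Gm)=H^3(S,\mu_\infty)$. Over $\CC$ this is the singular cohomology group $H^3(S,\QQ/\ZZ)$.
\end{lem}
\begin{proof}
We have $\Gm/\mu_\infty=\Gm\otimes\QQ$. On a regular scheme $H^i(\Gm)$ is torsion for $i\geq 2$ \cite[Proposition 1.4]{Gr}, so that $H^2$ and $H^3$ of $\Gm\otimes\QQ$ vanish. The same follows for $[X/G]$ by taking invariants.
\end{proof}

We write $\beta_\ell\in H^3(S,\mu_{\ell^\infty})$ for the $\ell$--primary part of $\beta$.

Let $\Sat(U)$ be the space of smooth and proper $U$--linear categories. This is an \'etale sheaf \cite{To2,AG}, and it is symmetric monoidal with unit $\Perf(U)$. Line bundles act on the unit, which gives an $E_\infty$--map $B^2\Gm\to\Sat$ and hence an action of $B^2\Gm$ on $\Sat$. A gerbe $\alpha$ acts by tensoring with the category $\Perf(U,\alpha)$ of twisted perfect complexes.

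\begin{df}
A category $\A\in\Sat(U)$ is \emph{geometric} if, \'etale locally on $U$, it is an admissible $U$--linear subcategory of $\Perf(Y)$ for a smooth projective morphism $Y\to U$.
\end{df}

A \emph{2--gerbe} on $S$ is a map $\beta:S\to B^3\Gm$. We use the same letter for its class in $H^3(S,\Gm)$. Its local trivializations form a $B^2\Gm$--torsor $\T_\beta$ on the \'etale site of $S$.

\begin{df}
A \emph{$\beta$--twisted family} on $S$ is a $B^2\Gm$--equivariant map $\T_\beta\to\Sat$, $\tau\mapsto\A_\tau$, whose values are geometric.
\end{df}

A pair $(\beta,\A)$ is thus the same as a section of the quotient sheaf $\Sat/B^2\Gm$ with geometric values. Lowering all degrees by one gives the usual definition of a twisted vector bundle.

\begin{nota}
The fiber $\A_s$ at a complex point $s$ is well defined up to equivalence. We set
$$\chi(\A)=\sum_i(-1)^i\dim\HH_i(\A_s),$$
and we write $\HH_*(\A)\neq0$ if $\HH_*(\A_s)\neq 0$. On a connected base neither depends on $s$, by Proposition \ref{kprop} below. For $\A_s=D^b(X)$ the number $\chi(\A)$ is the topological Euler characteristic $\chi(X)$.
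\end{nota}

\subsection{Anomalies and the twisted double}\label{anomalypar}
Call a geometric category $\A$ over $\CC$ \emph{connected} if $\HH^0(\A)=\CC$ and $\HH^{i}(\A)=0$ for $i<0$. An example is $D^b(X)$ for $X$ smooth, projective and connected. Let $\Aut(\A)$ be the group of isomorphism classes of autoequivalences.

Given a homomorphism $G\to\Aut(\A)$, choose functors $\Phi_g$ and isomorphisms $\Phi_g\Phi_h\cong\Phi_{gh}$. The two resulting isomorphisms $\Phi_g\Phi_h\Phi_k\cong\Phi_{ghk}$ differ by a scalar $\beta(g,h,k)$. Its class in $H^3(G,\CC^*)$ is the \emph{anomaly}. It vanishes exactly if the homomorphism comes from an action \cite{BO,BP}. In general $\A$ is a module over $G$--graded vector spaces with associator $\beta$, and in this way the pair $(G,\A)$ determines the twisted double $\dbg$.

The space of autoequivalences of $\A$ has $\pi_0=\Aut(\A)$, $\pi_1=\CC^*$ and no higher homotopy. Hence the component of $\A$ in $\Sat(\CC)$ is a principal $B^2\CC^*$--bundle over $B\Aut(\A)$, classified by the associator above. So a homomorphism $G\to\Aut(\A)$ with anomaly $\beta$ is a twisted family over $[pt/G]$. Its 2--gerbe is $\beta$, up to a sign which depends on conventions and plays no role.

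\subsection{Splitting families}
\begin{prop}\label{splitprop}
Let $S$ be an orbifold and $p:P\to S$ a smooth projective surjection with $p^*\beta=0$. Then there is a $\beta$--twisted family $\A$ with $\HH_*(\A)\neq0$.
\end{prop}
\begin{proof}
Fix a trivialization $\sigma$ of $p^*\beta$. If $\tau$ trivializes $\beta$ over an affine $U$ \'etale over $S$, the difference $p^*\tau-\sigma$ is a gerbe $\alpha_\tau$ on $P_U$. The assignment $\tau\mapsto\Perf(P_U,\alpha_\tau)$ is equivariant. By Gabber's theorem \cite{dJ} the gerbe $\alpha_\tau$ is the class of a Brauer--Severi scheme $Y\to P_U$, and $\Perf(P_U,\alpha_\tau)$ is a semiorthogonal component of $\Perf(Y)$ \cite{Be}. So the family is geometric. In characteristic zero, twisting by an Azumaya algebra does not change Hochschild homology \cite{TV}. Therefore $\HH_*(\A_s)\cong\HH_*(P_s)\neq0$.
\end{proof}

\subsection{Two reductions}
\begin{lem}\label{varietylem}
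For an orbifold $S$ there are a smooth connected variety $S'$ and a morphism $S'\to S$ which induces an equivalence between the categories of finite \'etale covers, and an isomorphism on $H^3(-,\Gm)$ for each such cover.
\end{lem}
\begin{proof}
Let $S=[X/G]$. Choose a representation $V$ of $G$ such that the complement of the free locus $V^\circ$ has codimension at least $3$, and put $S'=(X\times V^\circ)/G$. The fiber $V^\circ$ of $S'\to S$ is $4$--connected. Now use Lemma \ref{torsionlem}.
\end{proof}

\begin{lem}\label{fieldlem}
A smooth complex variety together with a 2--gerbe and a twisted family is defined over a finitely generated subfield $k\subset\CC$.
\end{lem}
\begin{proof}
The functor $\Sat$ commutes with filtered colimits of rings. On objects this is the main theorem of \cite{To1}, and on mapping spaces it holds because functors between smooth and proper categories are perfect bimodules. For $i\geq2$ the group $\pi_i$ of the space of autoequivalences of $\A$ is $\HH^{1-i}(\A)$, and the Hochschild cochain complex is perfect and commutes with base change. A bound on its Tor amplitude therefore defines a truncated, $B^2\Gm$--stable subsheaf $\Sat'\subset\Sat$ which commutes with filtered colimits. As the base is quasi--compact, we may choose the bound so that $\Sat'$ contains our family.

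The sheaf $\Sat'/B^2\Gm$ is again truncated. So a section is given by finitely many data on a truncated hypercover, and it descends to some $k$. The same is true of the finitely many \'etale opens $U$, morphisms $Y\to U$ and admissible embeddings which show that the family is geometric.
\end{proof}

\section{Twisted modules over $K$--theory}

\subsection{General setup}\label{setuppar}
Fix a prime $\ell$. We treat two cases at the same time. In the first, $\cx$ is the hypercomplete pro--\'etale $\infty$--topos \cite{BS} of a connected variety over a field of characteristic zero. In the second, $\cx$ is the $\infty$--topos of spaces over $BG$ for a finite group $G$, and $\Gm$ stands for the discrete group $\CC^*$. In both cases we put
$$O=\Zl=\lim\ZZ/\ell^n,\qquad \omega=\Zl(1)=\lim\mu_{\ell^n},\qquad \mu=\mu_{\ell^\infty}=\Ql(1)/\Zl(1).$$
Modules and tensor products are derived, and $\otimes$ is taken over $O$ unless indicated. Since $\Gm$ is $\ell$--divisible, its $\ell$--completion is a map
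$$\delta:\Gm\longrightarrow\omega[1].$$
Its restriction to $\mu$ is the Bockstein of $\Zl(1)\to\Ql(1)\to\mu$, and it kills the roots of unity of order prime to $\ell$.

\begin{assumption}
We are given a sheaf of $E_\infty$--rings $E$ on $\cx$ and an $E_\infty$--map $B\Gm\to GL_1(E)$. The homotopy sheaves of $E$ form the graded ring $\bigoplus_{j\in\ZZ}\Zl(j)$, with $\Zl(j)$ in degree $2j$, and the induced map $\Gm[1]\to(\pi_2E)[2]$ is $\delta[1]$.
\end{assumption}

Then $B^2\Gm$ acts on the stack of $E$--modules, and \emph{$\beta$--twisted $E$--modules} are defined as before, as equivariant maps $\tau\mapsto M_\tau$ on $\T_\beta$. Since $B\Gm$ is connected, the homotopy sheaves $\pi_iM_\tau$ do not depend on $\tau$. They descend to $O$--modules $\pi_iM$ on $\cx$.

\subsection{The Atiyah class over the sphere}
Let $L$ be the cotangent complex of $O$ as an $E_\infty$--algebra over the sphere spectrum $\Sph$. Let $J$ be an $O$--module and $d:L\to J$ a derivation. The trivial square zero extension $B=O\oplus J$ has an augmentation $\epsilon:B\to O$ and two sections $s,t:O\to B$, given by the derivations $0$ and $d$.

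A $B$--module $P$, regarded as an $O$--module through $s$, sits in a cofiber sequence $\epsilon^*P\otimes J\to P\to\epsilon^*P$. Let
$$\partial(P):\epsilon^*P\longrightarrow\epsilon^*P\otimes J[1]$$
be the connecting map. For an $O$--module $N$ we set $\kappa^d_N=\partial(t^*N):N\to N\otimes J[1]$.

\begin{lem}\label{atiyahlem}
\begin{enumerate}
\item $\kappa^d$ is a natural transformation of exact functors on the $\infty$--category of $O$--modules. It commutes with restriction to objects of $\cx$.
\item For $f:J\to J'$ we have $\kappa^{fd}_N=(1\otimes f[1])\circ\kappa^d_N$.
\item $\kappa^d_N=0$ if $N=O\otimes_{\Sph}W$ for a sheaf of spectra $W$.
\end{enumerate}
\end{lem}
\begin{proof}
The cofiber sequence is functorial in $P$ and in $J$, which gives (1) and (2). In (3) we have $t^*N=B\otimes_{\Sph}W=s^*N$, and the sequence splits.
\end{proof}

Now put $e=\tau_{\geq0}E$ and $R=\tau_{\leq2}e$. The maps in the Postnikov tower of a connective $E_\infty$--algebra are square zero extensions \cite[Corollary 7.4.1.28]{HA}. So there are a derivation $d:L\to\omega[3]$ and a cartesian square of $E_\infty$--algebras augmented over $O$
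\begin{equation}\label{squareeq}
\begin{CD}
R@>>>O\\
@VVV @VV{t}V\\
O@>{s}>>B
\end{CD}
\qquad\qquad B=O\oplus\omega[3].
\end{equation}
From now on $d$ and $B$ have this meaning.

\begin{lem}\label{twolem}
There is a derivation $d':L\to\mu[2]$ with $2d'=0$ and $d=\delta\circ d'$.
\end{lem}
\begin{proof}
The map from the constant sheaf $\ZZ$ to $O$ is an equivalence modulo $\ell$, so that $L_{O/\ZZ}/\ell=0$. As $\omega$ is $\ell$--complete, the group of derivations with values in $\omega[3]$ is
$$\Hom_{D(\ZZ)}\bigl(L_{\ZZ/\Sph},\,R\Gamma(\cx,\omega)[3]\bigr).$$
The cofiber of $\Sph\to\ZZ$ has lowest homotopy group $\ZZ/2$ in degree $2$. By \cite[Theorem 7.4.3.1]{HA} the same holds for $L_{\ZZ/\Sph}$. Moreover $L_{\ZZ/\Sph}\otimes\QQ=0$. The complex $R\Gamma(\cx,\omega)[3]$ has no homotopy above degree $3$, and its $\pi_3=H^0(\cx,\omega)$ is torsion free. Hence $d$ vanishes on $\tau_{\geq3}L_{\ZZ/\Sph}$ and factors through $(\ZZ/2)[2]$, so that $2d=0$. It therefore lifts along the Bockstein to $(\frac12\omega/\omega)[2]$, and $\frac12\omega/\omega$ is a subsheaf of $\mu$.
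\end{proof}

\begin{nota}
We fix $d'$ and write $\kappa_N=\kappa_N^{d'}:N\to N\otimes\mu[3]$. By Lemma \ref{atiyahlem} we have $2\kappa_N=0$ and $\kappa^d_N=(1\otimes\delta)\circ\kappa_N$. For odd $\ell$ we have $\kappa_N=0$.
\end{nota}

\subsection{The twisting equation}
\begin{prop}\label{keyprop}
Let $M$ be a $\beta$--twisted $E$--module. Then there is an (untwisted) $O$--module $N$ on $\cx$ with $\pi_0N=\pi_0M$, $\pi_1N=\pi_1M$ and no other homotopy, such that
\begin{equation}\label{keyeq}
(1\otimes\delta)\circ\kappa_N=u\cdot(1_N\otimes\delta\beta)\qquad\text{in }\Hom(N,N\otimes\omega[4])
\end{equation}
for a unit $u\in\Zl^*$.
\end{prop}

The unit only records our identifications, and its value will not matter.

\begin{proof}
Since $GL_1(e)=GL_1(E)$, the modules $M'_\tau=R\otimes_e\tau_{\geq0}M_\tau$ form a $\beta$--twisted $R$--module. The sheaf $GL_1(O)$ is discrete, so $B\Gm\to GL_1(O)$ is canonically trivial. Therefore the modules $O\otimes_RM'_\tau$ descend to an $O$--module $N$ on $\cx$. Locally $\pi_2E$ has a generator $b$, and $O$ is the cofiber of $b:e[2]\to e$. As $b$ acts invertibly on $M_\tau$, the module $N$ is locally $\tau_{\leq1}\tau_{\geq0}M_\tau$. This gives its homotopy sheaves.

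Let $F$ be the fiber of $GL_1(B)\to GL_1(O)$. It is a sheaf of $E_\infty$--groups of type $K(\omega,3)$. Its classifying sheaf $BF$ classifies locally free $B$--modules $P$ of rank one with an identification $\epsilon^*P=O$. Because \eqref{squareeq} is cartesian, the fiber of $GL_1(R)\to GL_1(O)$ is $\Omega F$. The map $B\Gm\to GL_1(R)$ thus deloops to an $E_\infty$--map
$$\lambda:B^2\Gm\to F .$$
By the Assumption, $\lambda$ is $\delta[2]$ up to an automorphism of $\omega$.

The square \eqref{squareeq} attaches to every $R$--module with reduction $N$ an isomorphism $t^*N\to s^*N$ which reduces to the identity along $\epsilon$. This construction is symmetric monoidal. On an invertible $R$--module with trivialized reduction, that is on a point of $B\Omega F$, it returns the corresponding point of $F$, or its inverse, according to the orientation of loops. Applying it to the modules $M'_\tau$ we obtain isomorphisms
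$$\varphi_\tau:t^*N\to s^*N ,$$
and the map $\tau\mapsto\varphi_\tau$ on $\T_\beta$ is equivariant along $\lambda^{\pm1}$. It therefore extends to the $F$--torsor induced from $\T_\beta$. This means that there is an isomorphism
\begin{equation}\label{isoeq}
t^*N\cong s^*N\otimes_BP
\end{equation}
which reduces to the identity of $N$, where $P$ is classified by $\pm\lambda_*\beta\in H^1(\cx,F)$.

As an $O$--module through $s$, the right hand side of \eqref{isoeq} is $N\otimes P$. Taking connecting maps gives $\kappa^d_N=1_N\otimes\partial(P)$.

It remains to compute $\partial(P)\in H^4(\cx,\omega)$. The construction $P\mapsto\partial(P)$ is a pointed map of sheaves $BF\to K(\omega,4)$. On loops it is the equivalence $1+x\mapsto\pm x$ from $F$ to the fiber of $B\to O$. A pointed equivalence of Eilenberg--MacLane sheaves is induced by an isomorphism of their coefficients, and the automorphisms of $\omega$ are the elements of $\Zl^*$. Hence $\partial(P)=u\cdot\delta\beta$.
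\end{proof}

\section{$K$--theory and weights}

In this section $k\subset\CC$ is a finitely generated field containing $\sqrt{-1}$, and $\bar k\subset\CC$ is its algebraic closure. We let $S_0$ be a smooth, geometrically connected variety over $k$. Then $\bar S=S_0\otimes_k\bar k$ is an object of the pro--\'etale site of $S_0$.

\subsection{Weights}
Lisse $\Zl$--sheaves have finitely generated stalks and may have torsion. They form an Abelian subcategory of the $O$--modules which is closed under extensions \cite[\S6.8]{BS}.

\begin{df}
A lisse sheaf $\F$ on $S_0$ has \emph{weight} $w$ if every simple subquotient of $\F\otimes\Ql$ extends to a lisse sheaf, pointwise pure of weight $w$, on some model of $S_0$ of finite type over $\ZZ$.
\end{df}

\begin{rmk}\label{weightrmk}
This property passes to subquotients and extensions, and it behaves in the usual way under duals and tensor products. It is also \'etale local. Indeed, let $U\to S_0$ be an \'etale cover and $\F$ a simple $\Ql$--sheaf such that $\F|_U$ has weight $w$. The fundamental groups of the components of $U$ have open image, so $\F|_U$ is semisimple and extends to a pure sheaf on a regular model of $U$. After shrinking, this model is an \'etale cover of a model of $S_0$. The descent datum extends, because restricting lisse sheaves from a normal scheme to its generic points is fully faithful.
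\end{rmk}

\begin{lem}\label{weightlem}
Let $C$ be a bounded complex of $O$--modules on $S_0$ whose $i$--th cohomology sheaf is lisse of weight $i$ for all $i$. Then the restriction map
$$H^3(S_0,C\otimes\Ql(1))\longrightarrow H^3(\bar S,C\otimes\Ql(1))$$
is zero.
\end{lem}
\begin{proof}
The image consists of Galois invariants. The target is an iterated extension of subquotients of finitely many groups $H^{3-i}(\bar S,\F(1))$ with $\F$ simple of weight $i$. Choose a smooth model $f:\mathcal S\to\mathrm{Spec}\,A$ of $S_0$, with $A$ finitely generated over $\ZZ$, on which these $\F$ extend to pure sheaves. After shrinking $\mathrm{Spec}\,A$ the sheaves $R^af_!\F^\vee$ are lisse. By Deligne's theorem \cite[3.3.1]{D2} they are mixed of weights at most $a-i$. By Poincar\'e duality a Frobenius element at a closed point of $\mathrm{Spec}\,A$ acts on $H^{3-i}(\bar S,\F(1))$ with weights at least $(3-i)+i-2=1$. So it does not have the eigenvalue $1$, and there are no invariants.
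\end{proof}

\subsection{The $K$--theory of a family}
Let $K_\ell=L_{K(1)}K$ be the $K(1)$--localization of algebraic $K$--theory at $\ell$. This is a lax symmetric monoidal functor on categories, and it takes semiorthogonal decompositions to direct sums. We will use the following results.

\begin{itemize}
\item[(K1)] On varieties over $k$ or $\CC$, the presheaf $K_\ell/\ell^n$ is an \'etale hypersheaf. Its homotopy sheaves are $\mu_{\ell^n}^{\otimes j}$ in degree $2j$ and zero in odd degrees. They are generated by the powers of the Bott class, which comes from the map $B\Gm\to K$ given by line bundles. This is Thomason's theorem \cite{Th} together with the rigidity theorem of Gabber and Suslin; see also \cite{CM}.
\item[(K2)] For a category $\A$ over $\CC$, the spectrum $K_\ell(\A)$ is naturally the $\ell$--completion of Blanc's topological $K$--theory $\Ktop(\A)$ \cite[\S3]{AH}.
\item[(K3)] For a smooth projective complex variety $Y$, the spectrum $\Ktop(\Perf(Y))$ is the complex $K$--theory of $Y(\CC)$, and the natural Chern character identifies its complexification with periodic cyclic homology \cite{Bl}.
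\end{itemize}

Passing to direct summands in (K3) and in the Hodge decomposition, we get the following for a geometric category $\A$ over $\CC$. The groups $\Ktop_0(\A)$ and $\Ktop_1(\A)$ are finitely generated, and their ranks are the dimensions of the even and the odd part of $\HH_*(\A)$.

Let $U$ be \'etale over $S_0$ and $\A\in\Sat(U)$. Pull the \'etale hypersheafification of $V\mapsto K_\ell(\A_V)$ back to the pro--\'etale site of $U$ and complete it at $\ell$. Call the result $M(\A)$, and put $E=M(\Perf(S_0))$. By (K1), the ring $E$ with the map $B\Gm\to GL_1(E)$ satisfies the Assumption of \S\ref{setuppar}.

\begin{prop}\label{kprop}
A $\beta$--twisted family $\A$ on $S_0$ gives a $\beta$--twisted $E$--module $M$. The sheaf $\pi_iM$ is lisse of weight $-i$. The ranks of $\pi_0M$ and $\pi_1M$ are the dimensions of the even and the odd part of $\HH_*(\A_s)$, for any complex point $s$.
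\end{prop}
\begin{proof}
The functor $M$ is lax symmetric monoidal. For a gerbe $\alpha$ the map
$$M(\Perf(U,\alpha))\otimes_EM(\A_\tau)\to M(\A_{\tau+\alpha})$$
is an equivalence, since $\alpha$ is locally trivial. Hence $\tau\mapsto M(\A_\tau)$ is a twisted $E$--module.

By Remark \ref{weightrmk} the remaining claims are \'etale local. We may thus assume that $M$ is a direct summand of $M(\Perf(Y))$ for a smooth projective $f:Y\to U$. By (K1) and the Postnikov filtration there is a spectral sequence
$$R^af_*\Zl(j)\Longrightarrow\pi_{2j-a}M(\Perf(Y)),$$
in which only finitely many $a$ occur. Its terms are lisse by smooth and proper base change, and of weight $a-2j$ by \cite{D2}. So $\pi_iM$ is lisse of weight $-i$.

By proper base change the fiber of $M(\Perf(Y))$ at $s$ is $K_\ell(\Perf(Y_s))$, compatibly with the decomposition into summands. The fiber of $\pi_iM$ is therefore $\pi_iK_\ell(\A_s)$, which is $\Ktop_i(\A_s)\otimes_{\ZZ}\Zl$ by (K2).
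\end{proof}

\subsection{Removing the Bockstein}
\begin{prop}\label{strongprop}
Let $\A$ be a $\beta$--twisted family on $S_0$. Let $N$ be the module which Proposition \ref{keyprop} attaches to $M$, or to its shift $M[-1]$. Then $N$ is dualizable, and after restriction to $\bar S$
\begin{equation}\label{strongeq}
\kappa_N=u\cdot(1_N\otimes\beta_\ell)\qquad\text{in }\Hom_{\bar S}(N,N\otimes\mu[3]).
\end{equation}
\end{prop}
\begin{proof}
A lisse sheaf locally has a finite free resolution, so $N$ is dualizable. Let $C=\End(N)$. Its cohomology sheaves are lisse. After tensoring with $\Ql$ they are $\mathscr Hom(\pi_0N,\pi_1N)$ in degree $-1$, an extension of $\End(\pi_0N)$ and $\End(\pi_1N)$ in degree $0$, and $\mathscr Hom(\pi_1N,\pi_0N)$ in degree $1$. For both choices of $N$ the weight of $\pi_1N$ is one less than that of $\pi_0N$. So Lemma \ref{weightlem} applies to $C$.

Consider the class $x=\kappa_N-u(1_N\otimes\beta_\ell)$ in the middle term of the exact sequence
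$$H^3(S_0,C\otimes\Ql(1))\longrightarrow H^3(S_0,C\otimes\mu)\stackrel{\delta}{\longrightarrow}H^4(S_0,C\otimes\omega).$$
Since $\delta\beta=\delta\beta_\ell$, equation \eqref{keyeq} says that $\delta x=0$. So $x$ comes from the left hand term, and it vanishes on $\bar S$ by Lemma \ref{weightlem}.
\end{proof}

\begin{rmk}
The coefficients in \eqref{strongeq} are discrete. This is what allows us to descend from the universal cover to a finite cover below. Equation \eqref{keyeq} on $\bar S$ says nothing about a divisible class $\beta$.
\end{rmk}

\section{Twisting}

\subsection{The 2--gerbes which twist}
\begin{thm}\label{mainthm}
Let $S$ be an orbifold, for instance a smooth connected complex variety, and let $\beta\in H^3(S,\Gm)$. The following are equivalent.
\begin{enumerate}
\item There is a $\beta$--twisted family $\A$ on $S$ with $\HH_*(\A)\neq0$.
\item There is a smooth projective surjection $p:P\to S$ with $p^*\beta=0$.
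\item There is a finite \'etale surjection $p:P\to S$ with $p^*\beta=0$.
\end{enumerate}
Moreover every $\beta$--twisted family $\A$ satisfies $2\chi(\A)\cdot\beta=0$.
\end{thm}

\begin{proof}
Clearly (3) implies (2), and (2) implies (1) by Proposition \ref{splitprop}.

Let $\A$ be a $\beta$--twisted family. By Lemma \ref{varietylem} we may assume that $S$ is a variety. By Lemma \ref{fieldlem} we may assume that everything comes from a variety $S_0$ over a field $k$ as in Section 3. Since $H^3(\bar S,\mu)=H^3(S,\mu)$, it suffices to prove the claims on $\bar S$. Only finitely many $\beta_\ell$ are non--zero, so we may treat one prime at a time.

Taking traces in \eqref{strongeq} gives
$$u\,\chi(\A)\,\beta_\ell=\tr(\kappa_N)\qquad\text{in }H^3(\bar S,\mu),$$
where we used the ranks from Proposition \ref{kprop}. The right hand side is killed by $2$. This proves the last assertion.

Now assume $\HH_*(\A)\neq0$. Then $\pi_0M$ or $\pi_1M$ has positive rank. Replacing $M$ by $M[-1]$ if necessary, we may assume that $\pi_0N$ has positive rank. Let $\tilde S$ be the limit of the connected, pointed, finite \'etale covers of $\bar S$. It is an object of the pro--\'etale site on which all lisse sheaves are constant. So on $\tilde S$ there is a split surjection $\psi_0:\pi_0N\to O$. Let $\psi$ be the composite $N\to\pi_0N\to O$.

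By Lemma \ref{atiyahlem} (1) and (3) we have $(\psi\otimes1)\circ\kappa_N=\kappa_O\circ\psi=0$. Regard $\beta_\ell$ as a map $O\to\mu[3]$. Composing \eqref{strongeq} with $\psi\otimes 1$ then yields
$$\beta_\ell\circ\psi=0\qquad\text{in }\Hom_{\tilde S}(N,\mu[3]).$$
The cofiber sequence $(\pi_1N)[1]\to N\to\pi_0N$ gives an exact sequence
$$\Hom_{\tilde S}(\pi_1N,\mu[1])\longrightarrow\Hom_{\tilde S}(\pi_0N,\mu[3])\longrightarrow\Hom_{\tilde S}(N,\mu[3]).$$
Since $\mu$ is divisible, the first group is $H^1(\tilde S,D)$, where $D$ is the Pontryagin dual of a stalk of $\pi_1N$. The group $D$ is a union of finite groups and $\tilde S$ has no non--trivial finite \'etale covers. Hence $H^1(\tilde S,D)=0$.

It follows that $\beta_\ell\circ\psi_0=0$. As $\psi_0$ is split, $\beta_\ell$ vanishes in $H^3(\tilde S,\mu)$. This group is the colimit of the groups $H^3(S',\mu)$ over the finite covers $S'$ of $\bar S$. So $\beta_\ell$ vanishes on one of them, which proves (3).
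\end{proof}

Passing to a Galois cover, condition (3) says that $S=[X/G]$ for some $X$ on which $\beta$ is trivial. The 2--gerbes pulled back from $[pt/G]$, which are the ones used in \cite{KP}, are the basic examples.

\begin{cor}\label{modulicor}
Consider a section of $\Sat/B^2\Gm$ over an orbifold $S$ whose values are geometric categories with non--zero Hochschild homology. Then it comes from an untwisted family on a finite \'etale cover of $S$. If $S$ is simply connected, it comes from an untwisted family on $S$.\qed
\end{cor}

\begin{ex}
Let $S$ be a smooth cubic threefold. Then $H^3(S,\Gm)\cong(\QQ/\ZZ)^{10}$, and since $S$ is simply connected no non--zero class satisfies (1) or (2). On the other hand all of these 2--gerbes are trivial in the analytic topology, because $H^3(S,\mathcal O_S)=0$ and $H^4(S,\ZZ)$ is torsion free. The obstruction is thus invisible on the analytic 2--gerbe.
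\end{ex}

\subsection{Smooth projective families}
The implication from (2) to (3) can be read as a statement about the topology of algebraic families.

\begin{cor}\label{topcor}
Let $p:P\to S$ be a smooth projective surjection onto a smooth connected complex variety, with fiber $Y$.
\begin{enumerate}
\item If $S$ is simply connected, then $H_3(P,\ZZ)\to H_3(S,\ZZ)$ is surjective.
\item If $Y$ is connected and $H_1(Y,\ZZ)=0$, then every class in $H^2(Y,\QQ/\ZZ)$ extends to $P\times_SS'$ for some connected finite \'etale cover $S'\to S$.
\item If $Y$ is simply connected, then $\pi_3(P)\to\pi_3(S)$ is surjective.
\end{enumerate}
\end{cor}
\begin{proof}
(1) By Theorem \ref{mainthm} and Lemma \ref{torsionlem}, $p^*$ is injective on $H^3(S,\QQ/\ZZ)$. This is the Pontryagin dual of the claim.

(2) A class $\alpha\in H^2(Y,\QQ/\ZZ)$ has a finite monodromy orbit, so after a finite \'etale base change it is invariant. As $H^1(Y,\QQ/\ZZ)=0$, the only obstruction to extending it is the differential $\beta=d_3\alpha\in H^3(S,\QQ/\ZZ)$ of the Leray spectral sequence. We have $p^*\beta=0$. By the theorem $\beta$ dies on a further finite cover.

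(3) Base change to a cover does not alter the map $\pi_2(Y)\to\pi_2(P)$. By (2), every homomorphism from $\pi_2(Y)=H_2(Y,\ZZ)$ to $\QQ/\ZZ$ factors through it. So it is injective, and the claim follows from the homotopy sequence.
\end{proof}

\subsection{Case of a point}
Over $[pt/G]$ the factor $2$ can be removed.

\begin{thm}\label{ptthm}
Let $G$ be a finite group, $\beta\in H^3(G,\CC^*)$, and $\A$ a $\beta$--twisted family over $[pt/G]$. Then $\chi(\A)\cdot\beta=0$.

In particular, if $X$ is a connected smooth projective complex variety, the order of the anomaly of any homomorphism $G\to\Aut(D^b(X))$ divides $\chi(X)$.
\end{thm}
\begin{proof}
Restriction to a Sylow $\ell$--subgroup is injective on $\ell$--primary cohomology, so we may assume that $G$ is an $\ell$--group. We use the second case of \S\ref{setuppar}, with $E=K_\ell(\CC)$ and $M=K_\ell(\A)$. Proposition \ref{keyprop} gives a complex $N$ of $\Zl[G]$--modules. By (K2) its homotopy groups are $\Ktop_i(\A)\otimes_{\ZZ}\Zl$ for $i=0,1$. The map $\delta:H^3(G,\CC^*)\to H^4(G,\omega)$ is an isomorphism. So the trace of \eqref{keyeq} reads
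$$u\,\chi(\A)\,\beta=\tr(\kappa_N).$$
We have to show that the right hand side vanishes.

Traces in a stable symmetric monoidal $\infty$--category are additive along endomorphisms of cofiber sequences \cite{GPS}. This applies to maps $N\to N\otimes\mu[3]$, which we may view as endomorphisms after base change to $O\oplus\mu[3]$. By Lemma \ref{atiyahlem} (1), the class $\tr(\kappa_N)$ therefore depends only on the class of $N$ in the Grothendieck group of finitely generated $\Zl[G]$--modules, and it does so additively.

The only simple module of finite order is the trivial module $\ZZ/\ell$. Its class is zero, as it is the cokernel of $\ell:\Zl\to\Zl$. So all finite modules have class zero, and the class of a module only depends on its tensor product with $\Ql$.

By the theorem of Ritter and Segal \cite{Ri,Se}, every representation of an $\ell$--group over $\QQ$ is a difference of two permutation representations. Applying this to $\Ktop_i(\A)\otimes_{\ZZ}\QQ$, we find that the class of $N$ is an integral combination of the classes of the modules $\Zl[G/H]$. These are of the form $O\otimes_{\Sph}\Sph[G/H]$, so that $\kappa$ vanishes on them by Lemma \ref{atiyahlem} (3). Hence $\tr(\kappa_N)=0$. The last sentence of the theorem follows by \S\ref{anomalypar}.
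\end{proof}

\begin{cor}
Let $\A$ be a connected geometric category over $\CC$. Every finite subgroup of $\Aut(\A)$ of order prime to $\chi(\A)$ acts on $\A$. If $\A$ is the derived category of a twisted K3 surface, or the Kuznetsov component of a smooth cubic fourfold, then every anomaly is killed by $24$.\qed
\end{cor}

\begin{rmk}
The bound $24$ agrees with what moonshine suggests. The cocycle which governs generalized Mathieu moonshine lies in $H^3(M_{24},\CC^*)\cong\ZZ/12$ \cite{GPRV}, and $H^3(Co_0,\CC^*)\cong\ZZ/24$ \cite{JFT}. We do not claim to identify the anomalies of K3 surfaces with restrictions of these classes. We also do not know whether the factor $2$ in Theorem \ref{mainthm} is needed over a general base.
\end{rmk}

\subsection{Geometric realization of the twisted doubles}
It remains to see that the anomalies bounded by Theorem \ref{ptthm} do occur. The construction below is the geometric form of the mixed anomaly between a quotient group and the dual of a normal Abelian subgroup, which is well known in physics, see e.g.\ \cite{Ta}.

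Let $A$ be a finite $G$--module with character group $A^\vee$. Let $a\in Z^2(G,A)$ and $c\in Z^1(G,A^\vee)$. Let $\hat G$ be the extension of $G$ by $A$ with a section $g\mapsto\hat g$ such that $\hat g\hat h=a(g,h)\widehat{gh}$. Suppose that $\hat G$ acts on a connected smooth projective variety $Y$ and that $A$ acts freely. Put $X=Y/A$.

\begin{lem}\label{cuplem}
There is a homomorphism $G\to\Aut(D^b(X))$ whose anomaly is, up to sign, the cup product $a\cup c$.
\end{lem}
\begin{proof}
Identify $D^b(X)$ with the category of $A$--equivariant complexes on $Y$. Let $T_g=\hat g_*$, and let $L_\xi$ be the tensor product with $\xi\in A^\vee$. There is a canonical identification $T_gL_\xi=L_{g\xi}T_g$. The equivariant structure of $T_{gh}\F$, evaluated at $a(g,h)$, gives an isomorphism $T_gT_h\F\cong T_{gh}\F$. These isomorphisms are associative, as they describe the action of $G$ on $X$.

Put $\Phi_g=L_{c(g)}T_g$. The cocycle condition for $c$ gives isomorphisms
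$$\Phi_g\Phi_h\F=L_{c(gh)}T_gT_h\F\cong\Phi_{gh}\F .$$
Of the four isomorphisms which enter the associator, only the one for the pair $(g,h)$, applied to $\Phi_k\F$, differs on underlying complexes from its counterpart for $T$. It uses the equivariant structure of $T_{gh}L_{c(k)}T_k\F=L_{gh\cdot c(k)}T_{gh}T_k\F$. So it carries the extra scalar $\langle a(g,h),gh\cdot c(k)\rangle=(a\cup c)(g,h,k)$.
\end{proof}

\begin{prop}\label{realprop}
\begin{enumerate}
\item For every finite group $G$ and every $\beta\in H^3(G,\CC^*)$ there are an Abelian variety $X$ and a homomorphism $G\to\Aut(D^b(X))$ with anomaly $\beta$.
\item For every $n\geq1$ there are a connected smooth projective surface $X$ with $\chi(X)=n$ and a homomorphism $\ZZ/n\to\Aut(D^b(X))$ whose anomaly has order $n$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The class $\beta$ comes from $H^3(G,\mu_m)$ with $m=|G|$. Define $A$ by the exact sequence $0\to\mu_m\to\mathrm{Map}(G,\mu_m)\to A\to0$. The middle term has no higher cohomology, so $\beta$ is the image of some $a\in H^2(G,A)$ under the connecting map. The sequence splits as a sequence of Abelian groups. Hence the connecting map is, up to sign, the cup product with a class $c\in H^1(G,A^\vee)$.

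Embed $A$ into an Abelian variety $Y_0$, and let $Y\cong Y_0^{|G|}$ be the variety of $A$--equivariant maps $\hat G\to Y_0$. Then $\hat G$ acts on $Y$, and $A$ acts faithfully by translations. So $X=Y/A$ is an Abelian variety. Apply Lemma \ref{cuplem} to $c$ or to $-c$.

(2) Take $G=A=\ZZ/n$ and $\hat G=\ZZ/n^2$, and let $c:G\to A^\vee$ be the standard isomorphism. Then $a\cup c$ is the usual generator
$$(g,h,k)\mapsto\exp\Bigl(\frac{2\pi i\,k}{n}\Bigl\lfloor\frac{g+h}{n}\Bigr\rfloor\Bigr),\qquad 0\leq g,h,k<n,$$
of $H^3(\ZZ/n,\CC^*)\cong\ZZ/n$. Let $\hat G$ act faithfully by translations on an Abelian surface, and let $Y$ be the blow--up of one orbit. Then $\chi(Y)=n^2$ and $\chi(X)=n$.
\end{proof}

Thus every twisted Drinfel'd double arises from the derived category of a connected variety, and the divisibility in Theorem \ref{ptthm} cannot be improved.

\begin{thebibliography}{GPRV}

\bibitem[AMS]{AMS} M.~Abouzaid, M.~McLean and I.~Smith. \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}. arXiv:2110.14320.

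\bibitem[ARZ]{ARZ} A.~Adem, Y.~Ruan and B.~Zhang. \emph{A stringy product on twisted orbifold $K$--theory}. Morfismos 11 (2007).

\bibitem[AG]{AG} B.~Antieau and D.~Gepner. \emph{Brauer groups and \'etale cohomology in derived algebraic geometry}. Geom. Topol. 18 (2014).

\bibitem[AH]{AH} B.~Antieau and J.~Heller. \emph{Some remarks on topological $K$--theory of dg categories}. Proc. Amer. Math. Soc. 146 (2018).

\bibitem[ADR]{ADR} C.~Ausoni, B.~I.~Dundas and J.~Rognes. \emph{Divisibility of the Dirac magnetic monopole as a two--vector bundle over the three--sphere}. Doc. Math. 13 (2008).

\bibitem[BDR]{BDR} N.~A.~Baas, B.~I.~Dundas and J.~Rognes. \emph{Two--vector bundles and forms of elliptic cohomology}. London Math. Soc. Lecture Note Ser. 308 (2004).

\bibitem[BPX]{BPX} S.~Bai, D.~Pomerleano and G.~Xu. \emph{Cohomological splitting over rationally connected bases}. arXiv:2406.00931.

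\bibitem[BP]{BP} A.~Bayer and A.~Perry. \emph{Kuznetsov's Fano threefold conjecture via K3 categories and enhanced group actions}. arXiv:2202.04195.

\bibitem[BG]{BG} J.~C.~Becker and D.~H.~Gottlieb. \emph{The transfer map and fiber bundles}. Topology 14 (1975).

\bibitem[BO]{BO} T.~Beckmann and G.~Oberdieck. \emph{On equivariant derived categories}. arXiv:2006.13626.

\bibitem[Be]{Be} M.~Bernardara. \emph{A semiorthogonal decomposition for Brauer--Severi schemes}. Math. Nachr. 282 (2009).

\bibitem[BS]{BS} B.~Bhatt and P.~Scholze. \emph{The pro--\'etale topology for schemes}. Ast\'erisque 369 (2015).

\bibitem[Bl]{Bl} A.~Blanc. \emph{Topological $K$--theory of complex noncommutative spaces}. Compos. Math. 152 (2016).

\bibitem[CM]{CM} D.~Clausen and A.~Mathew. \emph{Hyperdescent and \'etale $K$--theory}. Invent. Math. 225 (2021).

\bibitem[dJ]{dJ} A.~J.~de Jong. \emph{A result of Gabber}. Preprint.

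\bibitem[D1]{D1} P.~Deligne. \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}. Publ. Math. IH\'ES 35 (1968).

\bibitem[D2]{D2} P.~Deligne. \emph{La conjecture de Weil II}. Publ. Math. IH\'ES 52 (1980).

\bibitem[DPR]{DPR} R.~Dijkgraaf, V.~Pasquier and P.~Roche. \emph{Quasi Hopf algebras, group cohomology and orbifold models}. Nuclear Phys. B Proc. Suppl. 18B (1990).

\bibitem[GPRV]{GPRV} M.~Gaberdiel, D.~Persson, H.~Ronellenfitsch and R.~Volpato. \emph{Generalised Mathieu Moonshine}. arXiv:1211.7074.

\bibitem[GPS]{GPS} M.~Groth, K.~Ponto and M.~Shulman. \emph{The additivity of traces in monoidal derivators}. J. K--Theory 14 (2014).

\bibitem[Gr]{Gr} A.~Grothendieck. \emph{Le groupe de Brauer II}. In: Dix expos\'es sur la cohomologie des sch\'emas, North--Holland, 1968.

\bibitem[JFT]{JFT} T.~Johnson-Freyd and D.~Treumann. \emph{$H^4(Co_0;\ZZ)=\ZZ/24$}. Int. Math. Res. Not. (2020).

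\bibitem[KP]{KP} R.~M.~Kaufmann and D.~Pham. \emph{The Drinfel'd double and twisting in stringy orbifold theory}. Internat. J. Math. 20 (2009).

\bibitem[LM]{LM} F.~Lalonde and D.~McDuff. \emph{Symplectic structures on fiber bundles}. Topology 42 (2003).

\bibitem[HA]{HA} J.~Lurie. \emph{Higher Algebra}. 2017.

\bibitem[Ri]{Ri} J.~Ritter. \emph{Ein Induktionssatz f\"ur rationale Charaktere von nilpotenten Gruppen}. J. Reine Angew. Math. 254 (1972).

\bibitem[Se]{Se} G.~Segal. \emph{Permutation representations of finite $p$--groups}. Quart. J. Math. Oxford 23 (1972).

\bibitem[TV]{TV} G.~Tabuada and M.~Van den Bergh. \emph{Noncommutative motives of Azumaya algebras}. J. Inst. Math. Jussieu 14 (2015).

\bibitem[Ta]{Ta} Y.~Tachikawa. \emph{On gauging finite subgroups}. SciPost Phys. 8 (2020).

\bibitem[Th]{Th} R.~W.~Thomason. \emph{Algebraic $K$--theory and \'etale cohomology}. Ann. Sci. \'Ecole Norm. Sup. 18 (1985).

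\bibitem[To1]{To1} B.~To\"en. \emph{Anneaux de d\'efinition des dg--alg\`ebres propres et lisses}. Bull. Lond. Math. Soc. 40 (2008).

\bibitem[To2]{To2} B.~To\"en. \emph{Derived Azumaya algebras and generators for twisted derived categories}. Invent. Math. 189 (2012).

\end{thebibliography}

\end{document}
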